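\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Om}{\Omega}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\co}{\operatorname{co}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Convex and saddle-shaped translators of the anisotropic mean curvature flow in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the complete translating graphs in $\R^3$ which are not entire, for the mean curvature flow with any smooth elliptic anisotropy and any smooth positive mobility. Besides grim reapers and convex wings, the list may contain surfaces of negative Gauss curvature, so that the convexity theorem of Spruck and Xiao can fail. We give a necessary and sufficient condition for its validity, and we show that this condition holds whenever the mobility is convex.
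\end{abstract}

\section{Introduction}

This paper deals with surfaces in $\R^3$ which move by translation under the anisotropic mean curvature flow
\[
V=M(\nu)\,H_F .
\]
Here $\nu$ is the exterior unit normal of the evolving set, $V$ is the velocity in the direction $-\nu$, $H_F={\rm div}\,DF(\nu)$ is the mean curvature associated with a smooth elliptic surface tension $F$, and $M$ is a smooth positive mobility. No symmetry is required of $F$ or $M$. The epigraph of a function $u$, defined on a domain $\Om\subseteq\R^2$, translates with velocity $e_3$ if and only if
\begin{equation}\label{eq}
\Q u:=a_{ij}(Du)\,u_{ij}=1\qquad\text{in }\Om,
\end{equation}
where
\[
a(p):=m(p)\,D^2f(p),\qquad f(p):=F(p,-1),\qquad m(p):=M(p,-1).
\]
We call a solution \emph{complete} if its graph is a complete surface.

In the isotropic case all complete solutions are known. Spruck and Xiao \cite{SX} proved that they are convex. Wang \cite{W} had shown that the only convex entire solution is the rotationally symmetric bowl of \cite{AW}, and that the other convex solutions are defined on strips. Hoffman, Ilmanen, Mart\'in and White \cite{HIMW} completed the picture: a strip of width larger than $\pi$ carries, up to translations, two tilted grim reapers and one strictly convex solution, the $\Delta$-wing (see also \cite{BLT} for existence). In high dimensions convexity fails \cite{DPW}.

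It is natural to ask whether the convexity theorem and the classification in strips survive in the presence of an anisotropy. Anisotropic translators were described by Cesaroni, Kr\"oner and Novaga \cite{CKN} for curves and under cylindrical symmetry, where \eqref{eq} reduces to an ordinary differential equation. When $F$ is the Euclidean norm, \eqref{eq} prescribes the mean curvature as a function of the normal, a problem studied in \cite{BGM}. The isotropic proofs do not carry over, since they use Simons' identity and Alexandrov reflection.

We show that the answer depends on a single function of one variable. Given a unit vector $e\in\R^2$, choose orthonormal coordinates with $e_2=e$ and set
\begin{equation}\label{width}
w_e(\tau):=\int_{\R}a_{11}(q,\tau)\,dq .
\end{equation}
This is the width of the grim reaper which is affine with slope $\tau$ in the direction $e$. In the isotropic case $w_e(\tau)=\pi\sqrt{1+\tau^2}$.

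In Section \ref{secsign} we prove that the Gauss curvature of a complete solution never vanishes, unless the solution is a grim reaper, and that it can be negative only if $\Om$ is a strip (Theorem \ref{sign}).

Section \ref{secclass} contains the classification (Theorem \ref{main}). A complete solution which is not entire is defined on a strip. If the strip has direction $e$ and width $b$, then there is a bijection
\[
\left\{\begin{array}{c}\text{complete solutions other than grim}\\ \text{reapers, up to translations}\end{array}\right\}
\longleftrightarrow
\left\{\begin{array}{c}\text{bounded components}\\ \text{of }\{w_e\ne b\}\end{array}\right\}.
\]
The solution is strictly convex if $w_e<b$ on the corresponding component, and it has negative Gauss curvature if $w_e>b$. Hence all complete solutions are convex if and only if every $w_e$ is quasiconvex. In Corollary \ref{convex} we check that this holds for every $F$ if $M$ is convex, which is the class of mobilities considered in \cite{CMNP}. In particular it holds for the flows $V=H_F$ and $V=F(\nu)H_F$. On the other hand, for
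\[
V=(1+\beta\,\nu_3^2)\,H,\qquad \beta\ge0,
\]
the convexity theorem is true if and only if $\beta\le2$ (Remark \ref{example}).

The proofs rest on the maximum principle and on the topology of the plane. Counting the nodal domains of the difference of two solutions goes back to Rad\'o \cite{R}, and was applied to translators in \cite{HIMW,HMW}. Barriers which are infinite along a line are in the spirit of \cite{JS}, and our uniqueness argument is modeled on that of Alexandrov \cite{A}. The main new point is Proposition \ref{key}, which bounds the number of nodal domains with no previous knowledge of the solution at infinity. We do not treat crystalline data, and about entire solutions we prove only that they are strictly convex.

\section{Notation and preliminary results}\label{secnot}

Throughout the paper $F,M:\R^3\setminus\{0\}\to(0,+\infty)$ are smooth and positively one-homogeneous, and $D^2F(\xi)$ is positive definite on $\xi^\perp$ for all $\xi\neq0$. Subscripts on $u,v,h,f,m,\phi$ denote partial derivatives. We often change orthonormal coordinates in $\R^2$, and we write $w$ for $w_{e_2}$. A smooth function is a supersolution (subsolution) if $\Q u\le1$ ($\Q u\ge1$). The comparison principle on bounded domains \cite[Thm. 10.1]{GT} is used without further mention.

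The matrix $\mathcal A:=M\,D^2F$ is zero-homogeneous, and its kernel at $P=(p,-1)$ is spanned by $P$. Hence $a_{11}(p)=\mathcal A(P)e_1\cdot e_1$ is comparable to $|e_1\wedge P|^2/|P|^2$, that is,
\begin{equation}\label{struct}
c\,\frac{1+p_2^2}{1+|p|^2}\le a_{11}(p)\le C\,\frac{1+p_2^2}{1+|p|^2}
\end{equation}
in all orthonormal coordinates. The same holds with the indices exchanged. Moreover $p_1^2\,a_{11}(p)=\mathcal A(P)\zeta\cdot\zeta$, where $\zeta=(0,p_2,-1)$. Therefore, for $p_2$ in a bounded set, each derivative of $a_{11}$ with respect to $p_2$ is bounded by a multiple of $a_{11}$. It follows that $w$ and
\[
X(p):=\int_{-\infty}^{p_1}a_{11}(q,p_2)\,dq
\]
are smooth, and that $c\sqrt{1+\tau^2}\le w(\tau)\le C\sqrt{1+\tau^2}$.

For $|t|<w(\tau)/2$ we define $\gamma_\tau(t)$ by
\[
X(\gamma_\tau'(t),\tau)=t+\frac{w(\tau)}2,\qquad\gamma_\tau(0)=0 .
\]
Then $a_{11}(\gamma_\tau',\tau)\gamma_\tau''=1$. The function $\gamma_\tau$ is convex, and by \eqref{struct} it tends to $+\infty$ at a logarithmic rate at both endpoints. We call \emph{grim reaper} with direction $e_2$ and slope $\tau$ any translate of the complete solution $\gamma_\tau(x_1)+\tau x_2$.

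We also need dilated and bent grim reapers. Let $\gamma_{\tau,\kappa}(t):=\kappa\gamma_\tau(t/\kappa)$, with $1/2\le\kappa\le2$. If $|\chi'-\tau|\le1$, then
\begin{equation}\label{bent}
\Big|\Q\big(\gamma_{\tau,\kappa}(x_1)+\chi(x_2)\big)-\frac1\kappa-a_{22}\chi''\Big|\le C|\chi'-\tau|,\qquad c\le a_{22}\le C,
\end{equation}
with constants depending on $\tau$. In particular, for every $\kappa\in(1,2]$ there is $\eta>0$ such that
\begin{equation}\label{wide}
\gamma_{\tau,\kappa}(x_1)+\chi(x_2)\ \text{ is a supersolution if }|\chi'-\tau|\le\eta\text{ and }\chi''\le\eta .
\end{equation}

The following classical result \cite{HW} applies to the difference of two solutions of \eqref{eq}, and to the directional derivatives of a solution.

\begin{theorem}\label{nodal}
Let $h$ be a nonconstant solution of an elliptic equation $b_{ij}h_{ij}+b_ih_i=0$ with smooth coefficients in a planar domain. Then $h$ has no local extrema, and at every point $x_0$
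\[
h(x)-h(x_0)=P(x-x_0)+O(|x-x_0|^{k+1}),
\]
where $P\ne0$ is a homogeneous polynomial of degree $k\ge1$ with $b_{ij}(x_0)\partial_{ij}P=0$. In particular, the critical points of $h$ are isolated.
\end{theorem}

There are thus $2k$ short segments issuing from $x_0$ on which $h-h(x_0)$ is alternately positive and negative. If the domain is convex, the $k$ negative segments lie in different components of $\{h<h(x_0)\}$. Otherwise a Jordan curve in $\{h\le h(x_0)\}$ would enclose a positive segment, and hence a local maximum.

We also recall a Bernstein-type theorem, see \cite{J} and \cite{FGM}.

\begin{theorem}\label{bern}
A complete connected immersed surface with $H_F=0$ and bounded second fundamental form, whose normals lie in an open hemisphere, is a plane.
\end{theorem}

The next two lemmas are due to Shahriyari \cite{Sh} in the isotropic case.

\begin{lemma}\label{compact}
Let $\Sigma_k$ be graphs of solutions $u^k$ of \eqref{eq}, and let $P_k=(x^k,u^k(x^k))$. Assume that the closed intrinsic ball of $\Sigma_k$ with center $P_k$ and radius $r_k$ is compact, where $r_k\to+\infty$. Then a subsequence of $\Sigma_k-P_k$ converges smoothly, as pointed surfaces, to the graph of a complete solution if $Du^k(x^k)$ is bounded, and to a vertical plane if $|Du^k(x^k)|\to+\infty$.
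\end{lemma}

\begin{proof}
The graphs satisfy $M(\nu)H_F=-\nu_3$. This equation and the equation $H_F=0$ are invariant under vertical translations, so in both cases $\nu_3$ solves the linearized equation. By the strong maximum principle, a complete connected solution with $\nu_3\le0$ either has $\nu_3<0$, or is a vertical cylinder with $H_F=0$, that is, a vertical plane.

The second fundamental form of $\Sigma_k$ is uniformly bounded at the centers of compact intrinsic unit balls. If not, the usual point selection and rescaling would give a complete nonflat surface with $H_F=0$, $\nu_3\le0$ and bounded curvature, against Theorem \ref{bern}. By Schauder estimates a subsequence converges to a complete surface with $\nu_3\le0$. If $\nu_3<0$ the limit is a graph, because two of its points with the same projection would produce two such points on $\Sigma_k$.
\end{proof}

\begin{lemma}\label{domain}
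The domain of a complete solution $u$ is the plane, a half-plane or a strip. On each line of $\partial\Om$ we have $|Du|\to+\infty$, and either $u\to+\infty$ or $u\to-\infty$, locally uniformly.
\end{lemma}

\begin{proof}
Let $\Om\ni x^k\to x\in\partial\Om$. By Lemma \ref{compact} we have $|Du(x^k)|\to+\infty$, since otherwise $\Om$ would contain discs of a fixed radius around infinitely many $x^k$. The limit plane projects onto a line through $x$. Every point of this line is a limit of points of $\Om$ along which $|Du|\to+\infty$, so the line lies in $\partial\Om$. As $\Om$ is connected, it is convex and bounded by one or two parallel lines.

Let $\{x_1=0\}$ be one of them. By the above, $|u_1|\to+\infty$ there, so $u$ is monotone in $x_1$ near this line, always in the same sense. The limit of $u$ as $x_1\to0$ is infinite by completeness, and it is locally uniform by Dini's theorem.
\end{proof}

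We now collect some upper barriers, and the estimates which follow from them.

\begin{lemma}\label{barrier}
There are $c_0,C_0>0$, depending only on $F$ and $M$, with the following property. If $A\ge1$, $|\chi'|\le A$, $\chi''\le c_0$ and $q\in\R$, then
\begin{align}
&\chi(x_2)+qx_1-C_0(1+q^2)A^2\log x_1, && x_1>0,\label{log}\\
&\chi(x_2)-C_0A^2\log\cos\frac{x_1}{C_0A}, && |x_1|<\frac\pi2C_0A,\label{cos}
\end{align}
and $\chi(x_2)$ itself are supersolutions.
\end{lemma}

\begin{proof}
Choose $c_0$ such that $c_0a_{22}\le1/2$. Let $\phi$ be one of the first two functions. By \eqref{struct}, $a_{11}(D\phi)\le C$ and $a_{11}(D\phi)(1+\phi_1^2)\le2CA^2$. In the two cases we have, respectively,
\[
\phi_{11}=\frac{(q-\phi_1)^2}{C_0(1+q^2)A^2}\le\frac{1+\phi_1^2}{C_0A^2},\qquad
\phi_{11}=\frac1{C_0}+\frac{\phi_1^2}{C_0A^2}.
\]
So $a_{11}\phi_{11}\le3C/C_0\le1/2$ for $C_0$ large.
\end{proof}

An admissible choice of $\chi$ is $\chi_A(t):=(c_0^{-2}A^4+A^2t^2)^{1/2}$. It satisfies $\chi_A(t)\ge A|t|$ and $\chi_A(0)=A^2/c_0$.

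\begin{lemma}\label{hull}
Let $u$ solve \eqref{eq} in a convex domain $\Om$, let $\Gamma\subset\Om$ be compact and connected, and let $\ell$ be an affine function with $u\le\ell$ on $\Gamma$. If the disc $B_r(x)$ is contained in the convex hull $\co\Gamma$, then
\[
u(x)\le\ell(x)+\lambda\log\frac{\diam\Gamma}{r},
\]
where $\lambda$ depends only on $F$, $M$ and $|D\ell|$.
\end{lemma}

\begin{proof}
We can assume $x\notin\Gamma$. Let $D$ be the component of ${\rm int}(\co\Gamma)\setminus\Gamma$ which contains $x$. The components of $\partial(\co\Gamma)\setminus\Gamma$ are open segments with endpoints in $\Gamma$. At most one of them meets $\partial D$, since an arc in $D$ joining two of them would disconnect $\Gamma$. If there is none, then $u\le\ell$ in $D$. Otherwise let $d$ be the distance from the line containing that segment, and compare $u$ in $D$ with $\ell+\lambda\log(\diam\Gamma/d)$, which has the form \eqref{log}.
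\end{proof}

\begin{corollary}\label{transfer}
Let $u$ solve \eqref{eq} in a convex domain $\Om$, and let $|e|=1$. Let $\sigma:[0,+\infty)\to\Om$ be a curve such that $\sigma(t)-te$ is bounded and $\limsup_{t\to+\infty}u(\sigma(t))/t\le\tau$. Then
\[
\limsup_{t\to+\infty}\frac{u(x+te)}t\le\tau\qquad\text{locally uniformly in }x\in\Om .
\]
\end{corollary}

\begin{proof}
Let $x$ vary in a compact subset of $\Om$. Take $r>0$ and a compact convex set $K\subset\Om$ which contains $\sigma(0)$ and all the discs $B_{4r}(x)$. For a large fixed $N$, the convex hull of $\Gamma_t:=K\cup\sigma([0,Nt])$ contains
\[
\Big(1-\frac1N\Big)B_{4r}(x)+\frac{\sigma(Nt)}N\supseteq B_r(x+te).
\]
Given $\tau'>\tau$, we have $u(y)\le C+\tau'\,y\cdot e$ on $\Gamma_t$, with $C$ independent of $t$. Lemma \ref{hull} then gives $u(x+te)\le\tau't+O(\log t)$.
\end{proof}

\begin{lemma}\label{across}
Let $u$ solve \eqref{eq} in a strip $S$ with direction $e_2$ and width at most $b$, and assume $|u_2|\le A$, with $A\ge1$. If $x,z\in S$ and $x_2=z_2$, then
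\[
u(x)\le u(z)+CA^2\log\frac{2b}{\dist(x,\partial S)},
\]
where $C$ depends only on $F$ and $M$.
\end{lemma}

\begin{proof}
We can assume $x_2=0$ and $x_1<z_1$. Let $\rho:=\dist(x,\partial S)$. In the strip $\{x_1-\rho/2<y_1<z_1\}$ the function
\[
u(z)+\chi_{2A}(y_2)+4C_0A^2\log\frac{b}{y_1-x_1+\rho/2}
\]
is a supersolution. It lies above $u$ on both boundary lines and for large $|y_2|$, hence also at $y=x$.
\end{proof}

\section{Nodal domains and sign of the Gauss curvature}\label{secsign}

In this section $u$ is a complete solution of \eqref{eq} in $\Om$. We say that a unit vector $e$ is \emph{transversal} if it is not parallel to $\partial\Om$. When $\Om=\R^2$, all unit vectors are transversal. We say that $e$ is \emph{descending} if $\Om+te\subseteq\Om$ for $t>0$ and
\[
\lim_{t\to+\infty}\frac{u(x+te)}t=-\infty\qquad\text{locally uniformly in }x\in\Om .
\]
In a wide domain, a linear upper bound along a thin set is enough to produce a descending direction.

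\begin{lemma}\label{descent}
Let $\Om$ be the plane or a half-plane. Let $\Gamma_k\subset\Om$ be compact connected sets with a common point, and let $y^k\in\Gamma_k$ satisfy $R_k:=|y^k|\to+\infty$ and $y^k/R_k\to e$. Assume that, for some $K>0$,
\[
\diam\Gamma_k\le KR_k\qquad\text{and}\qquad u\le KR_k\ \text{ on }\Gamma_k .
\]
Then $e$ is descending.
\end{lemma}

\begin{proof}
Fix $B>0$, and let $A:=B+4K+8$ and $L:=\pi C_0A/2$. Choose a closed disc $\overline B_{4L}(z)\subset\Om$, and add to $\Gamma_k$ this disc and a fixed segment joining it to $\Gamma_k$. The convex hull of the new set contains $B_{2L}(z^k)$, where $z^k:=(z+y^k)/2$. By Lemma \ref{hull}, for large $k$,
\[
u\le(K+1)R_k\qquad\text{in }\overline B_L(z^k).
\]
Take coordinates in which $z=0$ and $z^k=(0,s)$, so that $s=R_k/2+O(1)$. Let $C:=\max_{\overline B_L(z)}u$. We set $\chi(t)=C-Bt$ for $t\le s/2$, and then we let $\chi'$ increase to the constant value $A$ within an interval of fixed length, keeping $\chi''\le c_0$. This gives $\chi(s)=(K+2)R_k+O(1)$. The supersolution \eqref{cos} then lies above $u$ on the boundary of the rectangle $(-L,L)\times(0,s)$, hence inside. In particular $u(0,t)\le C-Bt$ for $0\le t\le s/2$.

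Letting $k\to+\infty$ we get $u(z+te)\le C-Bt$ for all $t\ge0$. Since $B$ is arbitrary, the conclusion follows from Corollary \ref{transfer}.
\end{proof}

Let now $g$ be a grim reaper with transversal direction, defined on the strip $S$. We consider
\[
h:=u-g\qquad\text{in the convex set }S\cap\Om .
\]
The set $\partial S\cap\Om$ has two components, which we call the \emph{sides}. Since $h\to-\infty$ there, each side has a connected one-sided neighborhood in which $h<0$. We note that
\begin{equation}\label{join}
\begin{minipage}{0.84\textwidth}
if $u=-\infty$ on a line of $\partial\Om$, then $h<0$ in all of $S\cap\Om$ near that line; if one of the two directions of $S$ is descending, then $h<0$ in all of $S$ far enough in that direction.
\end{minipage}
\end{equation}
In both cases $\{h<0\}$ contains a connected region which joins the two sides.

\begin{proposition}\label{key}
The closure of every component of $\{h<0\}$ meets one of the sides.
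\end{proposition}

\begin{proof}
We can assume $g=\gamma_\tau(x_1)+\tau x_2$. Suppose that the closure of a component $N$ meets neither side, and fix $y\in N$. Choose $\mu\ge1$ with $c\mu^2\ge1+C\mu$, where $c,C$ are the constants in \eqref{bent}. Then choose $\delta\in(0,1/\mu]$ with $h(y)<-2\delta$. For large $s$ we let $\eta:=\delta/\cosh(\mu s)$ and
\[
g^s(x):=\gamma_{\tau,1+\eta}(x_1)+\tau x_2+\eta\cosh(\mu x_2)-2\delta .
\]
In $S\cap\{|x_2|\le s\}$ this is a subsolution, because \eqref{bent} gives
\[
\Q g^s\ge1-\eta+(c\mu^2-C\mu)\,\eta\cosh(\mu x_2)\ge1 .
\]
By convexity $\gamma_{\tau,1+\eta}\le\gamma_\tau$, and by the logarithmic growth of $\gamma_\tau$ we have $\gamma_{\tau,1+\eta}\le C\log(1/\eta)$ in $S$. Hence, for some $K$ independent of $s$,
\begin{equation}\label{gs}
g^s\le g-\delta\quad\text{and}\quad g^s\le Ks\qquad\text{in }S\cap\{|x_2|\le s\}.
\end{equation}

As $s\to+\infty$ we have $g^s(y)\to g(y)-2\delta>u(y)$. Let $N_s$ be the component of $\{x\in S\cap\Om:\ |x_2|<s,\ u<g^s\}$ which contains $y$. By \eqref{gs}, $N_s\subseteq N$ and $u\le Ks$ in $N_s$. So $\overline{N_s}$ meets neither the sides nor a line on which $u=+\infty$. By \eqref{join} it does not meet a line on which $u=-\infty$. Thus $\overline{N_s}$ is a compact subset of $S\cap\Om$, and by the comparison principle it contains a point with $|x_2|=s$.

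In particular $\Om$ is not a strip. Along a sequence $s\to+\infty$ these points have $x_2$ of the same sign, say positive. By Lemma \ref{descent}, applied to the sets $\overline{N_s}$, the vector $e_2$ is descending. Since $N$ contains points with $x_2$ arbitrarily large, \eqref{join} shows that $N$ reaches the sides, which is a contradiction.
\end{proof}

For every $x_0\in\Om$ and every unit vector $e$ there is a unique grim reaper with direction $e$ which is \emph{tangent} to $u$ at $x_0$, that is, has the same value and gradient there.

\begin{corollary}\label{two}
Let $g$ be tangent to $u$ at $x_0$ and have transversal direction. Then $D^2u(x_0)\ne D^2g(x_0)$, and $\{h<0\}$ has exactly two components. Each of them contains a short segment issuing from $x_0$ and reaches exactly one side.

Moreover, $u=+\infty$ on $\partial\Om$, and no transversal vector is descending.
\end{corollary}

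\begin{proof}
By Proposition \ref{key} the set $\{h<0\}$ has at most two components, and only one if it joins the two sides. On the other hand $h$ vanishes at $x_0$ to an order $k\ge2$, so there are at least $k$ components, by the observation after Theorem \ref{nodal}. Hence $k=2$, and neither case of \eqref{join} occurs.
\end{proof}

\begin{theorem}\label{sign}
Let $u$ be a complete solution which is not a grim reaper. Then either $D^2u>0$ in $\Om$, or $\Om$ is a strip and $\det D^2u<0$ in $\Om$.
\end{theorem}

\begin{proof}
We first show that $\det D^2u$ has no zeros. Suppose that $D^2u(x_0)e=0$, with $|e|=1$. By \eqref{eq}, the tangent grim reaper with direction $e$ has the same Hessian as $u$ at $x_0$, so $e$ is not transversal by Corollary \ref{two}. Thus $\Om\neq\R^2$ and, taking $e_2$ parallel to $\partial\Om$, all zeros of $\det D^2u$ are critical points of $u_2$. They are isolated, because $u_2$ is not constant. Let $P$, of degree $k\ge2$, be the leading term of $u_2-u_2(x_0)$. Then
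\[
\det D^2u(x)=u_{11}(x_0)\,\partial_2P(x-x_0)+O(|x-x_0|^k),\qquad u_{11}(x_0)>0 .
\]
The polynomial $\partial_2P$ is not zero by ellipticity, and it changes sign by the maximum principle. So $\det D^2u$ changes sign in every punctured neighborhood of an isolated zero, which is impossible.

If $\det D^2u>0$, then $D^2u>0$ by \eqref{eq}. It remains to exclude that $\det D^2u<0$ when $\Om$ is the plane or a half-plane. Let $0\in\Om$ and let $\ell$ be the affine function tangent to $u$ at $0$. The function $u-\ell$ has no local extrema, and it has a nondegenerate saddle at $0$. Hence its two negative segments at $0$ lie in different components of $\{u<\ell\}$, and these components are unbounded, since $u=+\infty$ on $\partial\Om$. For every large $R$ we extend the two segments, within these components, to simple arcs in $\overline B_R$ which end on $\partial B_R$. Let $\Gamma_R$ be the union of the two arcs.

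By Lemma \ref{descent}, every nonzero limit point of $\Gamma_R/R$ as $R\to+\infty$ is a positive multiple of a descending vector. By Corollary \ref{two}, $\Om$ must then be a half-plane, and only the vectors $\pm e_2$ parallel to $\partial\Om$ can be descending. They cannot both be descending, for otherwise $u-g$ would attain its maximum, $g$ being a grim reaper whose closed strip lies in $\Om$. Say that $e_2$ is the descending one.

Then $\Gamma_R\subset\{x_2\ge-\eps_RR\}$ with $\eps_R\to0$, and both arcs reach the line $\{x_2=R/2\}$. We stop them when they first do so, and we join the endpoints by a segment. The resulting Jordan curve encloses one of the two positive segments of $u-\ell$ at $0$. Inside the curve, comparison with \eqref{log} gives
\[
u(x)-\ell(x)\le\lambda\log\frac{R/2+\eps_RR}{R/2-x_2}.
\]
The right-hand side tends to $0$ locally uniformly as $R\to+\infty$, and we get a contradiction.
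\end{proof}

\section{Classification and convexity of complete solutions}\label{secclass}

We call \emph{wing} a complete solution on a strip which is not a grim reaper. By Theorem \ref{sign}, wings can be studied through the Legendre transform
\[
v(p):=p\cdot x-u(x),\qquad p=Du(x),
\]
which is defined wherever $Du$ is a diffeomorphism. We have $Dv(p)=x$ and $D^2v=(D^2u)^{-1}$.

\begin{lemma}\label{legendre}
The matrix $D^2v-a$ is positive definite if $\det D^2u>0$, and negative definite if $\det D^2u<0$. Let $v,\tilde v$ be the transforms of two solutions whose Hessian determinants have the same sign, and let $\phi:=v-\tilde v$ on a common domain. Then $\phi_1$ satisfies the maximum and minimum principles, and if $\phi_1\equiv0$ then $\phi$ is affine.
\end{lemma}

\begin{proof}
Equation \eqref{eq} reads ${\rm tr}\,(a(D^2v)^{-1})=1$. Hence $T:=D^2v-a$ satisfies $\det T=\det a>0$, and it is definite. If $D^2v>0$, the eigenvalues of $a(D^2v)^{-1}$ lie in $(0,1)$, so $T>0$. If $D^2v$ has a negative direction, then $T<0$.

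From $\det T=\det\tilde T$ we get the elliptic equation $b_{ij}\phi_{ij}=0$, where $(b_{ij})$ is the cofactor matrix of $T+\tilde T$. This gives the last assertion. Dividing by $b_{22}$ and differentiating in $p_1$, we obtain an elliptic equation for $\phi_1$ with no zero order term.
\end{proof}

\begin{proposition}\label{unique}
Let $u$ be a wing on $\Om=(0,b)\times\R$. Then $Du$ is a diffeomorphism of $\Om$ onto $\R\times I$, where $I$ is a bounded component of $\{w\ne b\}$, and the sign of $\det D^2u$ is the sign of $b-w$ on $I$. Moreover
\begin{equation}\label{bc}
\begin{aligned}
&v_1(p)\to X(\bar p)&&\text{as }p\to\bar p\in\R\times\partial I,\\
&v_1(p)\to0\ \ (\text{resp. }b)&&\text{as }p_1\to-\infty\ \ (\text{resp. }+\infty),\text{ uniformly in }p_2\in I.
\end{aligned}
\end{equation}
The interval $I$ determines $u$ up to translations.
\end{proposition}

\begin{proof}
\emph{Step 1: $Du$ is injective.} This is clear if $D^2u>0$, so let $\det D^2u<0$. Suppose that $Du(x)=Du(y)$ with $x\ne y$, and assume first that the direction of $y-x$ is transversal. Let $g$ be the grim reaper with this direction which is tangent at $x$, and let $h:=u-g$. Then $g+h(y)$ is tangent at $y$. Exchanging the two points if needed, we have $h(y)\ge0$. By Corollary \ref{two}, the set $\{h<0\}\cup\{x\}$ joins the two sides. If $h(y)>0$, this contradicts Corollary \ref{two} at $y$. If $h(y)=0$, each component of $\{h<0\}$ contains an arc from $x$ to $y$. The two arcs enclose a positive segment at $x$, and hence a local maximum of $h$, which is impossible.

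So any two points with the same gradient have the same first coordinate. By Lemma \ref{legendre}, the local Legendre transforms of $u$ at $x$ and at $y$ differ by an affine function. Then $u(\cdot+y-x)-u$ is constant near $x$, and therefore in $\Om$ by Theorem \ref{nodal}. For a suitable $\tau$ the function $u-\tau x_2$ is periodic in $x_2$ and attains its minimum, against $\det D^2u<0$.

\emph{Step 2: the image $U:=Du(\Om)$.} Here we argue as in the Gauss map lemma of \cite{HIMW}. Let $Du(x^k)\to\bar p\in\partial U$. Then $|x^k_2|\to+\infty$ by Lemma \ref{domain}. By Lemma \ref{compact}, a subsequence of $u(x_1,x_2+x_2^k)-u(x^k)$ converges to a complete solution on a strip contained in $\Om$. By Step 1 the gradient of the limit takes values in $\partial U$, which has empty interior. So its Hessian determinant vanishes, and by Theorem \ref{sign} it is a grim reaper, with slope $\bar p_2$. We conclude that
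\[
\R\times\{\bar p_2\}\subseteq\partial U\qquad\text{and}\qquad w(\bar p_2)\le b .
\]
It follows that $U=\R\times I$ for an open interval $I$. If $I$ were unbounded, Lemma \ref{compact} at points with $u_1=0$ and $|u_2|\to+\infty$ would give a plane orthogonal to $e_2$ inside the slab $\{0\le x_1\le b\}$. Hence $I=(\tau_-,\tau_+)$ is bounded.

\emph{Step 3: $w(\tau_\pm)=b$.} The set $\{u_1=0\}$ is the curve $\tau\mapsto Dv(0,\tau)$, $\tau\in I$. By Step 2, for $\tau$ close to $\tau_\pm$ we have $u_{11}>0$ on this curve, so that $v_{22}\ne0$, and $|x_2|\to+\infty$. Each end of the curve is thus a graph over a half-line of the $x_2$-axis. The curve contains the minimum points of all the functions $u(\cdot,s)$, so the two half-lines point in opposite directions.

The two ends are treated in the same way. Consider the one with $x_2\to+\infty$, and let $\tau\in\{\tau_-,\tau_+\}$ be the limit of $u_2$ along it. Integrating along this end we get
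\begin{equation}\label{valley}
\min u(\cdot,s)=\tau s+o(s)\qquad\text{as }s\to+\infty .
\end{equation}
By Corollary \ref{transfer}, $u(x_1,s)\le\tau s+o(s)$ locally uniformly in $x_1\in(0,b)$.

Suppose that $w(\tau)<b$. Take $\kappa\in(1,2]$ with $\kappa w(\tau)<b$, and $\eta$ as in \eqref{wide}. Let $\chi(t)=C+(\tau-\eta)t$ for $t\le s/4$, and let $\chi'$ increase to the constant value $\tau+\eta$ within an interval of length $3$, keeping $\chi''\le\eta$. Then $\chi(s)=(\tau+\eta/2)s+O(1)$. For a large fixed $C$ and all large $s$, the supersolution $\gamma_{\tau,\kappa}(x_1-b/2)+\chi(x_2)$ lies above $u$ for $x_2=0$ and $x_2=s$, hence in between. So $u(b/2,s/4)\le C+(\tau-\eta)s/4$, which contradicts \eqref{valley}.

\emph{Step 4: conclusion.} By Step 3 the grim reapers found in Step 2 are defined on the whole of $\Om$. This gives the first limit in \eqref{bc}. Choosing for $x^k$ the minimum points on the cross-sections, it also shows that $Du$ is bounded on every closed strip contained in $\Om$. Hence $\dist(v_1(p),\{0,b\})\to0$ as $|p_1|\to+\infty$, uniformly in $p_2$. The sets $U\cap\{\pm p_1>L\}$ are connected, so the first limit in \eqref{bc} decides between $0$ and $b$, and the second one follows.

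For $\tau\in I$ we now have
\[
b-w(\tau)=\int_\R(v_{11}-a_{11})(q,\tau)\,dq ,
\]
which has the sign of $\det D^2u$ by Lemma \ref{legendre}. Together with Step 3, this shows that $I$ is a component of $\{w\ne b\}$.

Finally, let $\tilde u$ be a wing on $\Om$ with the same interval $I$. By \eqref{bc} and Lemma \ref{legendre} we have $v_1=\tilde v_1$, and $v-\tilde v$ is affine. This means that $\tilde u$ is a translate of $u$.
\end{proof}

We next show that all bounded components occur.

\begin{proposition}\label{exist}
Let $I=(\tau_-,\tau_+)$ be a bounded component of $\{w\ne b\}$. Then there is a wing on $\Om=(0,b)\times\R$ whose gradient has image $\R\times I$.
\end{proposition}

\begin{proof}
\emph{Step 1: a Dirichlet problem.} Let $\varphi$ be a smooth function on $\R$ with $\tau_-\le\varphi'\le\tau_+$. Near $\pm\infty$ we require $\varphi'=\tau_\pm$ if $w<b$ on $I$, and $\varphi'=\tau_\mp$ if $w>b$ on $I$. For small $\delta>0$ let $\Om_\delta:=(\delta,b-\delta)\times\R$. We claim that \eqref{eq} has a solution $u$ in $\Om_\delta$, with bounded first and second derivatives, such that
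\begin{equation}\label{dir}
u=\varphi(x_2)\ \text{ on }\partial\Om_\delta,\qquad u-\varphi\ \text{ is bounded},\qquad\tau_-\le u_2\le\tau_+ .
\end{equation}

The function $\varphi_\eps(t):=\varphi(\eps t)/\eps$ differs from $\varphi$ by a bounded function, and it is a supersolution for small $\eps$. Let $g^\pm$ be grim reapers on $\Om$ with slopes $\tau_\pm$. If $w<b$ on $I$, we take $\max(g^-,g^+)$ as a lower barrier. If $w>b$ on $I$, we take
\[
\gamma_{\varphi_\eps'(x_2),\kappa}(x_1-b/2)+\varphi_\eps(x_2),\qquad\kappa:=1-\delta/b .
\]
This function is smooth in $\overline{\Om_\delta}$ and satisfies $\Q=1/\kappa+O(\eps)$, so it is a subsolution for small $\eps$. In both cases the barrier differs from $\varphi$ by a bounded function. Hence a solution with boundary values $\varphi$ in a bounded smooth convex subdomain of $\Om_\delta$ satisfies $|u-\varphi|\le K$, with $K$ independent of the subdomain.

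At a boundary point of the subdomain, let $d$ be the distance from the supporting line, and let $\psi(d):=\mu^{-1}\log(1+kd)$, so that $\psi''=-\mu(\psi')^2$. In the region $\{\psi'(d)>1\}$, \eqref{struct} gives $\mp\Q(\varphi\pm\psi(d))\ge c\mu-C$. On the line where $\psi'=1$ we have $\psi=\mu^{-1}\log(k/\mu)$. So, taking first $\mu$ and then $k$ large, $\varphi\pm\psi(d)$ are barriers. They bound $|Du|$ on the boundary, and therefore everywhere, by the maximum principle for the derivatives of $u$.

All these barriers have bounded gradient. We may thus change $a(p)$ for large $|p|$ so that the equation becomes uniformly elliptic, solve the Dirichlet problem in the subdomains \cite[Thm. 12.5]{GT}, and obtain solutions of \eqref{eq}. Letting the subdomains exhaust $\Om_\delta$, we get $u$. Its second derivatives are bounded by the regularity theory for uniformly elliptic equations. The last condition in \eqref{dir} follows from the Phragm\'en--Lindel\"of principle in a strip, applied to $u_2$.

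We now fix $\tau_0\in I$ and let $\delta\to0$. The constants below do not depend on $\delta$.

\emph{Step 2: the case $w<b$ on $I$.} We choose $\varphi$ convex, with $\varphi''\le c_0$ and $\varphi(t)=\tau_0t$ for $|t|\le1/\delta$. Then $\varphi$ is a supersolution, and $u\le\varphi$. Take $\kappa\in(1,2]$ with $\kappa w(\tau_0)<b$, and $\eta$ as in \eqref{wide}. For $|x_2|\le1/\delta$ we compare $u$ with
\[
\gamma_{\tau_0,\kappa}(x_1-b/2)+\tau_0x_2+\eta\Big(\sqrt{1+x_2^2}-\frac1\delta\Big)+C,
\]
and we find that $\min(u-\tau_0x_2)\to-\infty$. By \eqref{dir} the minimum is attained at some point $y^\delta$, where $Du=(0,\tau_0)$. Since $u-\tau_0x_2\ge0$ on $\partial\Om_\delta$, Lemma \ref{compact} applies at $y^\delta$.

After translations in $x_2$ and $x_3$, a subsequence converges to a complete solution on a strip $\Om'\subseteq\Om$. The limit is $+\infty$ on $\partial\Om'$, so Lemma \ref{across} forces $\Om'=\Om$. Its gradient takes the value $(0,\tau_0)$, and $w(\tau_0)\neq b$. Hence it is a wing, and its interval is $I$.

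\emph{Step 3: the case $w>b$ on $I$.} Now we keep $\varphi$ fixed. It differs from $\min(\tau_-t,\tau_+t)$ by a bounded function. The functions $u-g^\pm$ are bounded above in $\Om_\delta$, and their suprema on $\partial\Om_\delta$ tend to $-\infty$. By the Phragm\'en--Lindel\"of principle, $\omega_\delta(s):=\min u(\cdot,s)$ satisfies
\[
\sup_{\R}\,(\omega_\delta-\varphi)\to-\infty .
\]
So Lemma \ref{compact} applies at every sequence of minimum points on cross-sections. Each limit is a complete solution on a strip contained in $\Om$, with $x_2$-derivative in $\overline I$. By Proposition \ref{unique} the width of this strip is $w(\tau)$ for some $\tau\in\overline I$, so it is at least $b$. Hence the strip is $\Om$, and the minimum points stay away from $\partial\Om$.

By \eqref{dir}, the function $\omega_\delta(s)-\tau_0s$ has a maximum point $s_\delta$. Let $\bar u$ be a limit obtained from the cross-sections $\{x_2=s_\delta\}$. By the above, $\min\bar u(\cdot,s)-\tau_0s$ attains its maximum at $s=0$. This is false for grim reapers with slopes $\tau_\pm$. Thus $\bar u$ is a wing, and its interval is $I$.
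\end{proof}

The last case to be considered is that of half-planes, which we exclude by comparison with wide wings.

\begin{proposition}\label{half}
There are no complete solutions on a half-plane.
\end{proposition}

\begin{proof}
Let $u$ be a complete solution on $\{x_1>0\}$. By Theorem \ref{sign} it is strictly convex, so it has no descending directions. By Lemma \ref{descent}, applied to segments, the convex sets $\{u\le\ell\}$ with $\ell$ affine contain no half-lines, and hence are compact. Thus $v$ is defined on all of $\R^2$. Since $v_1>0$ and $v_{11}>a_{11}$, we have $v_1>X$. Since $v(p)\ge Lp_1-u(L,0)$ for every $L>0$, we also have $v_1\to+\infty$ as $p_1\to+\infty$, locally uniformly in $p_2$.

For large $b$, let $I$ be the component of $\{w<b\}$ which contains $0$, and let $\tilde u$ be the corresponding convex wing on $(0,b)\times\R$. By \eqref{bc} and Lemma \ref{legendre}, $\tilde v_1\le v_1$ in $\R\times I$. So the minimum point $y$ of $\tilde u$ satisfies $y_1\le v_1(0)$. We reach a contradiction by showing that
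\begin{equation}\label{tip}
y_1\ge cb ,
\end{equation}
where all constants are now independent of $b$.

We can assume $y_2=0$ and $\tilde u(y)=0$. Let $K:=\{\tilde u\le b^2\}$ and $z\in K$. Since $w<b$ on $I$, we have $|\tilde u_2|\le Cb$. By Lemma \ref{across}, $\tilde u\le Cb^2$ on the two segments $[b/4,3b/4]\times\{0,z_2\}$. Between them we use the supersolution \eqref{cos}, centered at $x_1=b/2$, with
\[
A:=\frac{b}{2\pi C_0},\qquad\chi(t):=Cb^2+\chi_A\Big(t-\frac{z_2}2\Big)-\frac{A|z_2|}2 .
\]
At the center of the rectangle we get $0\le Cb^2+A^2/c_0-A|z_2|/2$. Hence $K\subseteq\{|x_2|\le C_1b\}$.

Let $\tau:=b/(4C_1)$, $\lambda:=c_1\tau^2$ and
\[
\phi(x):=\frac{b^2}2+\tau x_2-\lambda\log\Big(1+\frac{x_1}{\eps b}\Big).
\]
By \eqref{struct} we can fix $c_1>0$ so small that $\Q\phi=a_{11}\phi_1^2/\lambda>1$ wherever $|\phi_1|\ge\tau$. At the points of $K$ where $\phi>0$ we have $|\phi_1|\ge\lambda e^{-b^2/\lambda}/(\eps b)$. As $b^2/\lambda$ does not depend on $b$, this is at least $\tau$ for a small $\eps$ independent of $b$. Since $\tilde u\ge0$, and $\phi\le 3b^2/4<\tilde u$ on $\partial K$, the function $\phi-\tilde u$ cannot have a positive maximum in $K$. Therefore $\phi(y)\le0$, which gives \eqref{tip}.
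\end{proof}

Putting together Lemma \ref{domain}, Theorem \ref{sign} and Propositions \ref{unique}, \ref{exist} and \ref{half}, we obtain our main result.

\begin{theorem}\label{main}
A complete solution of \eqref{eq} is either entire with $D^2u>0$, or it is defined on a strip. Up to translations, the complete solutions on a strip with direction $e$ and width $b$ are exactly the following:
\begin{itemize}
\item one grim reaper with slope $\tau$, for each $\tau$ such that $w_e(\tau)=b$;
\item one wing with $D^2u>0$, for each component of $\{w_e<b\}$;
\item one wing with $\det D^2u<0$, for each bounded component of $\{w_e>b\}$.
\end{itemize}
For a wing, the corresponding component is the range of $Du\cdot e$.
\end{theorem}

Recall that a function on $\R$ is quasiconvex if its sublevel sets are intervals.

\begin{corollary}\label{convex}
All complete solutions of \eqref{eq} are convex if and only if $w_e$ is quasiconvex for every unit vector $e$.

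If $M$ is convex, then $w_e''>0$ for every $e$. In this case, up to translations, a strip with direction $e$ and width $b$ carries no complete solution if $b<\min w_e$, one grim reaper if $b=\min w_e$, and two grim reapers and one strictly convex wing if $b>\min w_e$.
\end{corollary}

\begin{proof}
The function $w_e$ is quasiconvex if and only if no set $\{w_e>b\}$ has a bounded component. So the first assertion follows from Theorem \ref{main}.

For the second one, we differentiate $w(\tau)=\int_\R(mf_{11})(q,\tau)\,dq$ twice and integrate by parts in $q$. The derivatives of order $k$ of $f$ and $m$ are $O(|q|^{1-k})$ by homogeneity, so there are no boundary terms, and
\[
w''(\tau)=\int_\R\big(m_{22}f_{11}-2m_{12}f_{12}+m_{11}f_{22}\big)(q,\tau)\,dq .
\]
Since $D^2f>0$ and $D^2m\ge0$, the integrand is nonnegative, and it is positive where $D^2m\ne0$. This happens for some $q$, because $m(q,\tau)\to+\infty$ as $q\to\pm\infty$. Hence $w''>0$, and we conclude by Theorem \ref{main}.
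\end{proof}

\begin{remark}\label{example}\rm
Let $F$ be the Euclidean norm and let $M(\nu)=1+\beta\nu_3^2$ on the unit sphere, with $\beta\ge0$. Then, for every $e$,
\[
w_e(\tau)=\pi\Big(s+\frac\beta{2s}\Big),\qquad s:=\sqrt{1+\tau^2}.
\]
This function is quasiconvex if and only if $\beta\le2$. For $\beta>2$ there is a complete translating graph of negative Gauss curvature exactly over the strips of width
\[
\pi\sqrt{2\beta}\le b<\pi\Big(1+\frac\beta2\Big).
\]
When the first inequality is strict, the strip also carries four grim reapers and two convex wings.
\end{remark}

\begin{remark}\rm
Saddle-shaped wings occur for every surface tension, and in any number. Start from $M=F$, take $b>\min w$, and choose $k$ distinct points $\tau_1,\dots,\tau_k$ in the interval $\{w<b\}$. Add to $m$ large nonnegative bump functions, supported in small discs around the points $(0,\tau_j)$. Then $w$ changes only near the points $\tau_j$, and $w(\tau_j)>b$. By Theorem \ref{main}, the strip $(0,b)\times\R$ carries at least $k$ wings of negative curvature and $k+1$ convex wings, no two of which are translates of each other.
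\end{remark}

\end{document}
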